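\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\m}{\mathsf m}
\newcommand{\n}{\mathsf n}
\newcommand{\vv}{\mathsf v}
\newcommand{\M}{\mathcal M}
\newcommand{\ub}{\bar u}
\newcommand{\jump}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Entropy stable schemes for $2\times2$ conservation laws]{Strong convergence of entropy stable schemes for $2\times2$ conservation laws with a single entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

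\begin{abstract}
We prove that uniformly bounded solutions of strictly dissipative entropy stable schemes converge strongly, along a subsequence, for genuinely nonlinear systems of two conservation laws in one space dimension, such as the isentropic Euler equations away from vacuum. The data may be large, the order of accuracy is arbitrary, and only one entropy inequality is used. The dissipation may degenerate at any rate on small oscillations, so no weak BV estimate is needed. The result covers componentwise TeCNO schemes of every order. It follows from a general compactness theorem with one entropy, although exact solutions with one entropy are known not to be compact. Instead of the div--curl lemma, the proof uses the relative entropy flux through curves steered by the solution, a minimal counterexample argument, and a Liouville theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

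We consider the Cauchy problem for a system of two conservation laws:
\begin{equation}\label{cl}
\pa_tu+\pa_xf(u)=0,\quad t>0,\ x\in\R,\qquad u|_{t=0}=u_0 .
\end{equation}
The unknown takes values in a compact convex set $K\subset\R^2$ of arbitrary size. On a neighborhood of $K$ the flux is smooth and satisfies the following assumptions.
\begin{enumerate}
\item[(H1)] The eigenvalues of $f'$ satisfy $\lambda_1<\lambda_2$. There are smooth coordinates $w=(w_1,w_2)$ such that $\nabla w_i$ is a left eigenvector for $\lambda_i$ and $\pa_i\lambda_i>0$, where $\pa_i=\pa/\pa w_i$.
\item[(H2)] There is a smooth pair $(\eta,q)$ with $q'=\eta'f'$ and $\eta''>0$.
\item[(H3)] If $u_\pm\in K$ and $s\in\R$ satisfy both $[f]=s[u]$ and $[q]=s[\eta]$, then $u_+=u_-$.
\end{enumerate}
Here $[\,\cdot\,]$ is the jump between $u_-$ and $u_+$. The basic example is the isentropic Euler system
\[
\pa_t\rho+\pa_xm=0,\qquad \pa_tm+\pa_x(m^2/\rho+\rho^\gamma)=0,\qquad\gamma\ge1,
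\]
with the mechanical energy as entropy, on any compact convex subset of $\{\rho>0\}$. In this case (H3) holds because the pressure is a strictly decreasing, strictly convex function of $1/\rho$. The choice $\gamma=2$ gives the shallow water equations.

We approximate \eqref{cl}, on cells of length $h$, by a conservative and entropy stable scheme:
\begin{equation}\label{scheme}
h\,\dot u_j+\hat f_{j+\frac12}-\hat f_{j-\frac12}=0,\qquad
h\,\frac{d}{dt}\eta(u_j)+\hat q_{j+\frac12}-\hat q_{j-\frac12}=-d_j\le0 .
\end{equation}
Let $\zeta_j=\eta'(u_j)$ be the entropy variables, and let $\Delta$ be the forward difference in $j$. We assume that there are integers $k,k'\ge1$, a constant $C$, and a nondecreasing function $\vartheta$ that is positive on $(0,\infty)$, all independent of $h$, such that
\begin{align}
|\hat f_{j+\frac12}-f(u_j)|+|\hat q_{j+\frac12}-q(u_j)|&\le C\sum_{|i-j|\le k'}|u_i-u_j|,\label{S1}\\
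\sum_{|i-j|\le k'}d_i&\ge\vartheta\big(|\Delta^k\zeta_j|\big).\label{S2}
\end{align}
The first condition is consistency. The second says that the scheme does dissipate, with no restriction on $k$ or on how fast $\vartheta$ vanishes at the origin. The question is whether bounded solutions of such a scheme converge strongly after shocks have formed.

\subsection{Literature Review}
Entropy stable schemes were developed by Tadmor \cite{T87}. LeFloch, Mercier and Rohde \cite{LMR} constructed entropy conservative fluxes of high order, and Fjordholm, Mishra and Tadmor \cite{FMT12,FMT13} combined them with ENO dissipation to obtain the TeCNO schemes. For systems, the general convergence theory of these methods produces measure-valued solutions \cite{FKMT}.

For two equations, strong convergence is usually derived from DiPerna's theorem \cite{D83}. It requires control of infinitely many entropy productions, whereas the scheme is built to control one. The others are then estimated through a weak BV bound, which is delicate at high order. For TeCNO this is the subject of the ENO--TV conjecture \cite{F16}, whose validity was recently found by Li and Wu \cite{LW} to depend on the parity of the order. For scalar laws, strong convergence is known for second order TeCNO schemes \cite{CF}, and Wei and Shu \cite{WS} proved it for a class of high order discontinuous Galerkin methods with convex flux.

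DiPerna \cite{D85} showed that two entropies suffice for the $p$-system at small amplitude. This raised the question of what can be obtained from the physical entropy alone, which Kirchheim, M\"uller and \v Sver\'ak \cite{KMS} cast as a differential inclusion. Lorent and Peng showed that the div--curl relations are then insufficient \cite{LP19}. Following Krupa's example with a nonconvex pressure \cite{Kr}, they have now constructed oscillating solutions that conserve energy exactly, near every state of a genuinely nonlinear $p$-system \cite{LP26}. So one entropy inequality does not by itself give compactness.

We show that it does once oscillations at the mesh scale are required to dissipate. To our knowledge this is the first compactness theorem with a single entropy for general systems satisfying (H1)--(H3), and the first strong convergence result for TeCNO schemes of every order for such systems.

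\subsection{Main result}

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H3)}. For a sequence $h\to0$, let $u^h$ be piecewise constant in $x$, with cell values that are absolutely continuous on $[0,T_0]$ and satisfy \eqref{scheme}--\eqref{S2} a.e. Suppose that $u^h$ takes values in $K$ and that $u^h(0,\cdot)\to u_0$ in $L^1_{loc}$.

Then a subsequence converges in $L^1_{loc}([0,T_0]\times\R)$ to a weak solution $u$ of \eqref{cl} with
\[
\pa_t\eta(u)+\pa_xq(u)\le0 .
\]
Moreover, $u$ has vanishing mean oscillation at every point outside a set of $\sigma$-finite $\mathcal H^1$ measure.
\end{theorem}

The componentwise TeCNO scheme has the flux
\begin{equation}\label{tecno}
\hat f_{j+\frac12}=\hat f^{\,ec}_{j+\frac12}-\tfrac12D_{j+\frac12}\jump{\zeta}_{j+\frac12}.
\end{equation}
Here $\hat f^{\,ec}$ is a Lipschitz entropy conservative flux of any order, as in \cite{LMR}. The matrix $D_{j+\frac12}$ is diagonal, with entries between two positive constants. Finally, $\jump{\zeta}_{j+\frac12}$ is the interface jump of the ENO reconstruction of order $k$, applied to each component of $\zeta$.

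\begin{corollary}\label{cor}
Theorem \ref{thm:main} applies to the scheme \eqref{tecno} for every $k$.
\end{corollary}

\begin{remark}
The bound $u^h\in K$ is a hypothesis, as it is in \cite{D83}. We do not prove that the limit is unique, or that it satisfies the other entropy inequalities. We also do not verify \eqref{S2} for ENO reconstruction in characteristic variables that change from one interface to the next. On the other hand, Theorem \ref{thm:abs} below does not refer to a grid, and it allows entropy production of either sign.
\end{remark}

\subsection{Idea of proof}
By \eqref{S2}, an oscillation of fixed size at the mesh scale costs a fixed amount of dissipation per unit length. Proposition \ref{prop:main} says that the same is true at every larger scale, and compactness follows from the maximal inequality. To prove the proposition we take an oscillation of almost minimal cost. If that cost tends to zero, the rescaled solutions conserve entropy in the limit. By minimality, their oscillations at smaller scales have bounded total length.

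The main step is to show that the remaining small oscillations decay. Near a $1$-characteristic, a primitive of $w_1$ solves a Hamilton--Jacobi equation up to a term quadratic in the $2$-waves. We cancel this term with a multiple of the primitive of $\eta$. We then evaluate the primitives along curves whose speed depends on the local state, in the manner of the shifts of Leger, Vasseur and Kang \cite{LV,KV}. All $2$-waves cross such a curve in the same direction, so the relative entropy flux has a sign and bounds their trace. A stopping rule of John--Nirenberg type makes the cubic errors small. The Hamilton--Jacobi equation then holds in both directions of time, which forces regularity, as in \cite{BCJS,Da}.

The limit therefore has finite production of all entropies, and we show that it is constant. This part uses the blow-up method of De Lellis, Otto and Westdickenberg \cite{DOW} and the non-crossing curves of Marconi \cite{Ma}. It extends the Liouville theorem of Ancona, Marconi and Talamini \cite{AMT}, in which all entropies are conserved; see also \cite{Tal}.

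\section{Reformulation of the main result}

We write $z=(t,x)$, and $Q_r(z)$ for the open square of center $z$ and side $2r$. Put
\[
\Phi(u)=\big((u,\eta(u)),\,(f(u),q(u))\big)\in\R^3\times\R^3 .
\]
For a field $P=(U,J)$ with values in $\R^3\times\R^3$, set $\dv P=\pa_tU+\pa_xJ$, $u=(U_1,U_2)$, and
\[
b_r(z)=\min_{c\in K}\Big(\fint_{Q_r(z)}|P-\Phi(c)|^2\Big)^{1/2}.
\]
We consider fields $P^n$ and Radon measures $\m^n\ge0$ on an open set $\mathcal O\subset\R^2$, and numbers $h_n\to0$, with the following properties.
\begin{enumerate}
\item[(A1)] $P^n$ is bounded in $L^\infty$, and $u^n$ takes values in $K$.
\item[(A2)] $|\dv P^n|\le\m^n$.
\item[(A3)] For every $\theta>0$ there is $R\ge1$, independent of $n$, such that $b^n_{h_n}(z)\le\theta$ whenever $Q_{Rh_n}(z)\subset\mathcal O$ and $\m^n(Q_{Rh_n}(z))\le h_n/R$.
\end{enumerate}

\begin{theorem}\label{thm:abs}
Assume {\rm(H1)--(H3)} and {\rm(A1)--(A3)}, and let $\m^n$ be locally uniformly bounded. Then, along a subsequence, $\m^n\rightharpoonup\m$ and $P^n\to\Phi(u)$ in $L^1_{loc}(\mathcal O)$ for some $u:\mathcal O\to K$. The limit has vanishing mean oscillation at every $z$ where $\m(Q_r(z))=o(r)$.
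\end{theorem}

Condition (A3) cannot be dropped: rescaled periodic extensions of the solutions in \cite[Theorem 1.1(a)]{LP26} satisfy (A1) and (A2) with $\m^n=0$, and they do not converge strongly.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U=(u_j,\eta(u_j))$ on the $j$th cell, and let $J$ interpolate the values $(\hat f,\hat q)_{j+\frac12}$ linearly. Then $\dv P=(0,0,-\m)$, where $\m=d_j/h$ on the $j$th cell. Since $P$ is bounded and $\m\ge0$, the measures $\m$ are locally uniformly bounded.

Suppose that (A3) fails. After rescaling to $h=1$ and translating, we obtain solutions on expanding squares whose dissipation tends to zero, while $b_1>\theta$ at a point of a fixed cell. The functions $u_j$ are uniformly Lipschitz, so a subsequence converges locally uniformly. By \eqref{S2} the limit satisfies $\Delta^k\zeta=0$. A bounded polynomial is constant, so the limit is independent of $j$. By \eqref{S1} and \eqref{scheme} it is independent of $t$ as well, and $P$ converges locally uniformly to a constant $\Phi(c)$. This contradicts $b_1>\theta$.

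Theorem \ref{thm:abs} now applies, and we pass to the limit in the weak form of \eqref{scheme}. The set where $\m(Q_r(z))\ne o(r)$ is $\sigma$-finite for $\mathcal H^1$ by \cite[Theorem 2.56]{AFP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{FMT12}, the scheme satisfies \eqref{scheme} with
\[
d_j=\tfrac14\Delta\zeta_j\cdot D_{j+\frac12}\jump{\zeta}_{j+\frac12}+\tfrac14\Delta\zeta_{j-1}\cdot D_{j-\frac12}\jump{\zeta}_{j-\frac12}.
\]
Consider one component of $\zeta$, and let $r_j\in(j-k,j]$ be the left end of the ENO stencil of cell $j$. We use two facts from \cite[Theorem 1.1 and Section 2]{FMT13}. First, $|\jump{\zeta}_{j+\frac12}|\le C|\Delta\zeta_j|$, which gives \eqref{S1}. Second,
\[
\jump{\zeta}_{j+\frac12}=\sum_{r_j\le r<r_{j+1}}c_{j-r}\,\Delta^k\zeta_r ,
\]
where the constants $c_i$ are nonzero and every nonzero term has the sign of $\Delta\zeta_j$. Hence $d_j\ge c|\Delta^k\zeta_r|^2$ for $r_j\le r<r_{j+1}$. Every integer $r$ lies in such a range for some $j$ with $|j-r|\le k$. This is \eqref{S2}.
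\end{proof}

\section{Preliminaries}

We extend $\lambda_1<\lambda_2$, as smooth functions of $w$, to a closed rectangle containing $w(K)$ in its interior. After a linear change of the time variable we may assume $|\lambda_i|\le\frac12$. An entropy pair is a solution $(g,\psi)$ of $\pa_i\psi=\lambda_i\pa_ig$, $i=1,2$. We state everything for the first family; the reflection $x\mapsto-x$ gives the statements for the second.

\subsection{Entropy pairs}
The pairs in part (2) below combine the exponential entropies of Lax \cite{Lax} with the cut entropies of Perthame and Tzavaras \cite{PT}.

\begin{lemma}\label{lem:ent}
Let $\xi\in w_1(K)$, $\pi=w_1-\xi$ and $\lambda^\xi=\lambda_1(\xi,w_2)$. The following hold uniformly in $\xi$.
\begin{enumerate}
\item There are smooth entropy pairs $(\Theta,\Xi)$ and $(g,\psi)$ with $\Theta\ge c>0$ on $\{\pi=0\}$ and
\begin{equation}\label{exp}
g=\Theta\pi+O(\pi^2),\qquad \Xi=\lambda^\xi\Theta+O(\pi^2),\qquad
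\psi=\lambda^\xi g+\tfrac12\Theta\,\pa_1\lambda_1\,\pi^2+O(|\pi|^3).
\end{equation}
\item For large $k$ there are pairs $(g^\pm_{\xi,k},V^\pm_{\xi,k}\,g^\pm_{\xi,k})$ that are bounded pointwise limits of smooth entropy pairs. The function $g^+_{\xi,k}$ is bounded below by a positive constant on $\{\pi>0\}$ and vanishes elsewhere. The same holds for $g^-_{\xi,k}$ on $\{\pi\le0\}$. On these sets,
\begin{equation}\label{vel}
V^\pm_{\xi,k}=\lambda_1\mp\frac{\pa_1\lambda_1}{k}\big(1-e^{-k|\pi|}\big)+O(k^{-2}).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
With $A=\lambda_1g-\psi$ and $B=\lambda_2g-\psi$, the entropy equations become
\[
\pa_1A=(\pa_1\lambda_1)g,\qquad \pa_2B=(\pa_2\lambda_2)g,\qquad g=\frac{B-A}{\lambda_2-\lambda_1}.
\]
We prescribe $A=0$ on $\{\pi=0\}$ and $B=\varrho(w_1)$ on the lower side of the rectangle. Picard iteration solves this Volterra system for every bounded Borel $\varrho$. The solution is smooth if $\varrho$ is smooth, and it is continuous under bounded pointwise convergence of $\varrho$.

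For (1), take $\varrho=1$ to define $\Theta$ and $\varrho=\pi$ to define $g$. On $\{\pi=0\}$ the equation for $B$ is a linear homogeneous ODE. This gives $\Theta>0$, $\Xi=\lambda_1\Theta$ and $g=\psi=0$ there. Differentiating in $w_1$ gives $\pa_1g=\Theta$ there. The expansions follow from the identity $\pa_1(\psi-\lambda^\xi g)=(\lambda_1-\lambda^\xi)\pa_1g$, which holds for every entropy pair.

For (2), take $\varrho=e^{k|\pi|}$ on the chosen side and $\varrho=0$ on the other. On the chosen side, $\|A/\varrho\|_\infty\le Ck^{-1}\|g/\varrho\|_\infty$. Solving the ODE for $B$, we find $g=\varrho\,(g_0+O(k^{-1}))$, with $g_0$ smooth, positive and independent of $k$. Integrating the equation for $A$ and using $V=\lambda_1-A/g$ gives \eqref{vel}.
\end{proof}

\subsection{Estimates on the relative quantities}
For $u,\ub\in K$ let $v=u-\ub$ and
\[
\eta(u|\ub)=\eta(u)-\eta(\ub)-\eta'(\ub)v,\qquad q(u;\ub)=q(u)-q(\ub)-\eta'(\ub)(f(u)-f(\ub)).
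\]
Let $r_1,r_2$ be the right eigenvectors at $\ub$. We approximate a smooth entropy pair $(g,\psi)$ by an affine function of $\Phi(u)$:
\begin{equation}\label{osc}
\tilde g=g(\ub)+g'(\ub)v+\alpha\,\eta(u|\ub),\qquad
\tilde\psi=\psi(\ub)+g'(\ub)(f(u)-f(\ub))+\alpha\,q(u;\ub),
\end{equation}
where $\alpha=g''(\ub)(r_2,r_2)/\eta''(\ub)(r_2,r_2)$.

\begin{lemma}\label{lem:rel}
For $u,\ub\in K$ and $\varsigma\in\R^2$,
\begin{gather}
|\tilde g-g|\le C|v|^2,\qquad |\tilde\psi-\psi-\lambda_1(\ub)(\tilde g-g)|\le C|v|^3,\label{rel1}\\
|\pa_{\ub}\tilde g\cdot\varsigma|\le C\big(|\nabla w_1(\ub)\cdot\varsigma|\,|v|+|\varsigma|\,|v|^2\big),\label{rel2}\\
q(u;\ub)-\lambda_1(\ub)\eta(u|\ub)\ge c|v|^2-C|w_1(u)-w_1(\ub)|^2-C|v|^3 .\label{rel3}
\end{gather}
\end{lemma}

\begin{proof}
Put $v_i=\nabla w_i(\ub)\cdot v$. The Hessian of any entropy is diagonal in the basis $r_1,r_2$. If an entropy pair vanishes to second order at $\ub$, its quadratic parts are therefore $\sum k_iv_i^2$ and $\sum\lambda_ik_iv_i^2$. For $(\tilde g-g,\tilde\psi-\psi)$ we have $k_2=0$. This gives \eqref{rel1}, and differentiating $\tilde g-g=k_1v_1^2+O(|v|^3)$ in $\ub$ gives \eqref{rel2}. For the relative entropy pair we have $k_2>0$, which gives \eqref{rel3}.
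\end{proof}

\subsection{A weighted inequality}

\begin{lemma}\label{lem:1d}
Let $F$ be locally bounded and measurable on $\R$, with $\inf F>0$. Let $W>0$ be locally Lipschitz, with $|\dot W|\le C_0\sqrt F\,W$. Define $T(t)>0$ by
\[
\int\big(T(t)-|s-t|\big)_+F(s)\,ds=1 .
\]
Then $T$ is $1$-Lipschitz. On the interval $|s-t|\le T(t)/2$ we have $\int F\,ds\le2/T(t)$, and $W(s)$ is comparable to $W(t)$. Moreover,
\[
\int WT^{-2}\,dt\le C\int WF\,dt ,
\]
where the constants depend only on $C_0$.
\end{lemma}

\begin{proof}
The first two assertions follow from the definition. Suppose $d:=T(t)-|s-t|>0$. By the Cauchy--Schwarz inequality,
\[
|\log W(t)-\log W(s)|\le C_0\sqrt{\log(T(t)/d)} .
\]
This gives the comparability, and also $W(t)\le CW(s)(T(t)/d)^{1/2}$. The Lipschitz bound gives $d\le T(s)\le2T(t)$. Hence
\[
\int\frac{W}{T^2}\,dt=\iint\frac{W(t)\,d_+}{T(t)^2}F(s)\,ds\,dt
\le C\int W(s)F(s)\int\frac{T(s)^{1/2}\,dt}{\max(|s-t|,T(s)/2)^{3/2}}\,ds ,
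\]
and the inner integral is an absolute constant.
\end{proof}

\section{Main proposition for proof of Theorem \ref{thm:abs}}

\subsection{Reduction to smooth fields on the plane}
Fix a nonnegative mollifier supported in $Q_1(0)$, and write $[\,\cdot\,]_r$ for mollification at scale $r$. By (A3) and Fubini's theorem, the part of a compact set where $b_h>\theta$ has area at most $C_\theta h$ times the $\m$-measure of a neighborhood of that set. Consequently, whenever $h_n\to0$ and $\m^n$ is locally bounded,
\begin{equation}\label{cons}
P^n-[P^n]_{h_n}\to0,\qquad P^n-\Phi(u^n)\to0\qquad\text{in }L^1_{loc}.
\end{equation}

Theorem \ref{thm:abs} is local. Given a square $Q\Subset\mathcal O$, we replace $P^n$ outside $Q$ by a constant $\Phi(c)$, and $\m^n$ by $\m^n|_{\overline Q}+C\mathcal H^1|_{\pa Q}$. We then mollify both at scale $h_n$. These operations preserve (A1)--(A3), with a larger $R$. So we may assume that $P^n$ is smooth on $\R^2$ and that $\m^n(\R^2)\le C$.

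Let $\mathcal F$ be the family of all triples
\[
\big(P^n(z_0+\lambda\,\cdot),\ \lambda^{-1}\m^n(z_0+\lambda\,\cdot),\ h_n/\lambda\big),\qquad z_0\in\R^2,\ \lambda>0 .
\]
They satisfy (A1)--(A3) with the same constants.

\subsection{Main proposition for the cost of oscillations}
For a measure $\m\ge0$ define the scale invariant quantity
\[
\M\m(z,r)=r\sup_{R\ge r}\frac{\m(Q_R(z))}{R^2}.
\]

\begin{proposition}\label{prop:main}
For every $\e_0>0$ there is $\delta>0$ such that, for all $(P,\m,h)\in\mathcal F$, $z\in\R^2$ and $r\ge h$,
\[
b_r(z)\ge\e_0\quad\Longrightarrow\quad\M\m(z,r)\ge\delta .
\]
\end{proposition}

\subsection{Compactness and regularity of the limit}
Proposition \ref{prop:main} and the Hardy--Littlewood inequality give $|\{b^n_r\ge\e_0\}|\le Cr/\delta$ for $r\ge h_n$. Hence
\[
\lim_{r\to0}\limsup_{n\to\infty}\|P^n-[P^n]_r\|_{L^1(Q)}=0 .
\]
So $P^n$ is precompact in $L^1(Q)$, and by \eqref{cons} every limit has the form $\Phi(u)$. If $\m(Q_r(z))=o(r)$, then $\limsup_n\M\m^n(z,r)\to0$ as $r\to0$. The proposition then shows that the mean oscillation of $u$ at $z$ vanishes. This proves Theorem \ref{thm:abs}, and it remains to prove Proposition \ref{prop:main}.

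\subsection{Notations}
1. In Section \ref{sec:osc}, the constants $c,C$ depend only on the system, on $K$ and on the bound in (A1), unless a dependence is indicated.\\
2. We drop the index $n$ when no confusion can arise.\\
3. For a function $u:\R^2\to K$, the quantity $b_r$ refers to $P=\Phi(u)$.\\
4. We denote by $\omega_r(z)^2$ the variance of $w_1(u)$ on $Q_r(z)$.

\section{Oscillation estimates}\label{sec:osc}

We call $u:\R^2\to K$ \emph{tame} if $\dv\Phi(u)=0$ and there is a measure $\n\ge0$ with $\M\n(0,1)<\infty$ such that
\begin{equation}\label{tame}
\int_{Q_r(z)}b_\ell^2\le C\ell r\Big((\ell/r)^{1/2}+\M\n(z,r)\Big)\qquad\text{for all }z\text{ and }0<\ell\le r\le1 .
\end{equation}
The goal of this section is the following statement.

\begin{proposition}\label{prop:osc}
There is $\e_*>0$ with the following property. Let $(P^n,\m^n,h_n)\in\mathcal F$ satisfy $h_n\to0$ and $\m^n\to0$ locally. Suppose that there are measures $\n^n\ge0$ with $\M\n^n(0,1)\le2$ and
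\begin{equation}\label{pack}
h_n\le r\le1,\quad b^n_r(z)\ge\e_*\quad\Longrightarrow\quad\M\n^n(z,r)\ge1 .
\end{equation}
Then a subsequence of $P^n$ converges in $L^2_{loc}$ to $\Phi(u)$, where $u$ is tame.
\end{proposition}

\subsection{Estimate in a characteristic tube}
Fix a scale $\ell\le\frac1{10}$ and dilate so that $\ell=1$. Then \eqref{pack} holds for $h\le r\le10$. Set
\[
\beta(z)=\n(Q_{10}(z))+\mathbf 1_{\{\M\n(z,1)\ge1/100\}} .
\]
By \eqref{pack}, we have $\beta\ge1$ wherever $b_{10}\ge\e_*$. A \emph{characteristic} is a solution of $\dot\Gamma=\lambda_1([u]_1(t,\Gamma))$.

\begin{lemma}\label{lem:tube}
There are $c_1,C_1>0$ such that for every $M\ge1/c_1$ one can choose $\e\in(0,M^{-2})$, independent of $\ell$ and of the sequence, with the following property. Assume the hypotheses of Proposition \ref{prop:osc} with $\e_*=\e^6$, fix a bounded region, and let $n$ be large. If an arc of a characteristic in this region satisfies
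\begin{equation}\label{hyp}
T\ge\frac1\e,\qquad\int_{|t-t_0|\le T}\Big(b_{10}^2+\frac\beta\e\Big)(t,\Gamma(t))\,dt\le\frac1T ,
\end{equation}
then
\[
\int_{|t-t_0|\le c_1T}\Omega(t,\Gamma(t))\,dt\le\frac{C_1}{M^2T},\qquad\text{where }\ \Omega(z)=\fint_{Q_{c_1}(z)}\omega_{1/M}^2 .
\]
\end{lemma}

\begin{proof}
We consider arcs satisfying \eqref{hyp} with $\e\to0$, where $n$ may be taken as large as we wish for each $\e$. It suffices to show that $\limsup T\int\Omega\,dt\le CM^{-2}$ along a subsequence. The symbol $o(1)$ refers to the limit $\e\to0$.

Let $t_0=0$ and $a=1/T\le\e$. For a fixed region, $a$ is bounded below, while $\m$ and $P-\Phi(u)$ tend to zero in $L^1$ as $n\to\infty$. The terms they produce can thus be made smaller than any given power of $a$. We call such terms \emph{negligible} and usually omit them. Write
\[
y=x-\Gamma(t),\quad\ub(t)=[u]_1(t,\Gamma(t)),\quad v=u-\ub(t),\quad b(t)=b_{10}(t,\Gamma(t)),\quad\vv(t)^2=\int_{|y|\le4}|v|^2dx ,
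\]
and $\xi=w_1(\ub(0))$. The \emph{tube} is $\mathcal T=\{|t|\le T/2,\ |y|\le1\}$.

For $|t'-t|\le1$ we have
\begin{equation}\label{basic}
|\dot\ub(t')|\le Cb(t),\qquad\Big|\frac{d}{dt'}w_1(\ub(t'))\Big|\le Cb(t)^2,\qquad\int_{t-1}^{t+1}\vv^2\le Cb(t)^2 .
\end{equation}
For the second bound, mollify the conservation law and note that the function $u\mapsto\nabla w_1(\ub)\cdot(f(u)-\lambda_1(\ub)u)$ has a critical point at $\ub$. Since $b^3\le\e_*b^2+C\beta$, \eqref{hyp} and \eqref{basic} give, on $|t|\le T-1$,
\begin{equation}\label{basic2}
\int\vv^2dt\le Ca,\qquad\int b^3dt\le C\e a,\qquad|w_1(\ub(t))-\xi|\le Ca .
\end{equation}

\medskip
\noindent$\bullet$ \textbf{Stopping radii.}
For $z=(t,x)\in\mathcal T$, let $s=s(z)$ be the largest radius in $[h,1]$ for which
\[
b_s(z)\ge\e_*\qquad\text{or}\qquad|[u]_s(z)-\ub(t)|\ge\e ,
\]
and let $s=h$ if there is none. Put $u^*=[u]_s(z)$. We call $z$ \emph{bad} if $b_s(z)\ge\e_*$, or $b(t)\ge\e_*$, or $s=h$ and $b_h(z)>\e^2a^4$.

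If $z$ is not bad, then $|[u]_1(z)-\ub(t)|\le C\e_*<\e$, so $s<1$. By continuity in the radius, $|u^*-\ub(t)|\le\e$. If equality holds we call $z$ \emph{far}. Otherwise $s=h$, and we call $z$ \emph{fine}. In both cases $\ub$ varies by at most $C\e_*$ on $[t-s,t+s]$.

Let $\mathcal B$ be the union of the intervals $(t-s,t+s)$ over all bad points. We claim that
\begin{equation}\label{badtimes}
|\mathcal B|\le C\e a .
\end{equation}
By (A3), bad points of the third kind contribute a negligible set. For the first two kinds, \eqref{pack} leaves two possibilities. Either $\beta\ge1$ along $\Gamma$ on $[t-1,t+1]$, or $\n(Q_R(z))\ge R/2$ for some $R\in[s,1]$. By Vitali's lemma, the intervals with the latter property cover a set of measure at most $C\n(\{|t|\le T/2+1,\ |y|\le3\})$. Both contributions are bounded by $C\int\beta\,dt\le C\e a$.

Next we show that
\begin{equation}\label{cubic}
\int_{\mathcal T}|v|^3\le C\e a .
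\end{equation}
By \eqref{basic2}, it suffices to bound the area of $\{|v|>2\e\}$ by $C\e a$. Its bad points are covered by \eqref{badtimes}. At its fine points $|u-[u]_h|>\e$, so they are negligible by \eqref{cons}. We cover the far points by squares $Q=Q_{s(z)}(z)$ with bounded overlap, using Besicovitch's theorem. On each of them $\fint_Q|v|^2\ge c\e^2$, and Chebyshev's inequality gives
\[
|Q\cap\{|v|>2\e\}|\le C\e_*^2\e^{-2}|Q|\le C\e^8\int_Q|v|^2 .
\]
Summing over the squares proves \eqref{cubic}.

\medskip
\noindent$\bullet$ \textbf{Construction of three potentials.}
Let $(g,\psi)$ and $(\Theta,\Xi)$ be the pairs of Lemma \ref{lem:ent}(1). Form $(\tilde g,\tilde\psi)$ and $(\tilde\Theta,\tilde\Xi)$ by \eqref{osc} at the state $\ub(t)$. They are affine functions of $\Phi(u)$, so we may evaluate them at $P$; we write $\tilde g\{P\}$, and so on. Define $G$, up to a constant, by
\[
\pa_xG=\tilde g\{P\},\qquad\frac{d}{dt}G(t,\Gamma(t))=\big(\dot\Gamma\,\tilde g\{P\}-\tilde\psi\{P\}\big)(t,\Gamma(t)).
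\]
Define $Z$ in the same way from $(\tilde\Theta,\tilde\Xi)$, and $E$ from $(\eta(\cdot|\ub),q(\cdot\,;\ub))$.

Up to a term with negligible integral in time, $\pa_tG+\tilde\psi\{P\}=\int_\Gamma^x\pa_{\ub}\tilde g\cdot\dot\ub\,dx'$. By \eqref{rel2}, \eqref{basic} and \eqref{basic2},
\begin{equation}\label{defect}
|\pa_tG+\tilde\psi\{P\}|\le e(t)\quad\text{for }|y|\le4,\qquad\int e\,dt\le C\e a .
\end{equation}
The same holds for $Z$. For $E$ it holds with $e=C|\dot\ub|\vv$, so that $\int e\,dt\le Ca$. All three potentials are Lipschitz up to a uniformly negligible error.

The means $E_\pm(t)$ of $E$ over $3\le\pm y\le4$ satisfy $|\dot E_\pm|\le C\vv^2+e$. They differ by at most $Ca$ at a time when $\vv\le Ca$. Also, $E$ is nondecreasing in $x$ up to a negligible error. Hence
\begin{equation}\label{oscE}
\operatorname{osc}E\le Ca\qquad\text{on }\{|t|\le T-1,\ |y|\le3\}.
\end{equation}
At a far point, the mean of $\pa_xE$ on $Q_s(z)$ is at least $c\e^2$. Therefore
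\begin{equation}\label{farsize}
\e^2s(z)\le Ca\qquad\text{at far points.}
\end{equation}

Let $G_0(t)$ and $Z_0(t)$ be the means of $G$ and $Z$ over $|y|\le1$, normalized to vanish at $t=0$. By \eqref{exp} and \eqref{rel1}, $|\dot G_0|\le C(\vv^2+a^2)+e$ and $|\dot Z_0|\le C(\vv+a)+e$. So
\begin{equation}\label{means}
|G_0|\le Ca,\qquad|Z_0(t)|\le C(|t|/T)^{1/2}+C\e .
\end{equation}
We introduce the coordinates
\[
\tau=a\int_0^t\kappa\,dt',\qquad X=Z_0(t)+\Theta(\ub(t))\,y,\qquad\text{where }\ \kappa=(\Theta\,\pa_1\lambda_1)(\ub).
\]
By \eqref{means}, the tube contains a square $\mathcal R=\{|\tau|\le\sigma,\ |X|\le\sigma\}$ of fixed size. The functions $G-G_0$ and $Z-X$ are Lipschitz and bounded by $C(\vv+a)$. Since $\int\vv^2\le Ca$, it follows that
\begin{equation}\label{crude}
|G|+|Z-X|\le Ca^{1/3}\qquad\text{on }\mathcal T .
\end{equation}

\medskip
\noindent$\bullet$ \textbf{Construction of steered curves.}
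We build polygonal curves, forward or backward in time. From a vertex $z$ we take a step of duration $s(z)/2$. If $z$ is not bad, we put $p=(w_1(u^*)-\xi)/a$ and $v^*=u^*-\ub(t)$ during the step, and use the speed
\[
\dot x=\lambda_1(\xi,w_2(u^*))+aV\,\pa_1\lambda_1(u^*).
\]
Here either $V$ is a constant in a fixed bounded range, or $V=p$. In both cases $|ap|+|\dot x-\dot\Gamma|\le C\e$. If $z$ is bad, the step runs parallel to $\Gamma$, and we put $p=0$ and $v^*=0$.

Consider a step from a vertex that is not bad. Average $G$ over horizontal segments of length $sb_s(z)^{1/2}$ attached to the step, and differentiate in time. Since $\fint_{Q_s(z)}|P-\Phi(u^*)|\le Cb_s(z)$, the increment of $G$ along any part of the step satisfies
\[
\Big|\Delta G-\int(\dot x\,\tilde g-\tilde\psi)(u^*)\,dt\Big|\le Csb_s(z)^{1/2}+\int e\,dt .
\]
The same holds for $Z$ and $E$. We now sum over the steps of an arc contained in $\mathcal T$. A complete far step has $sb_s^{1/2}\le s\e^3\le C\e\int|v^*|^2dt$. An incomplete far step has $s\e^3\le C\e a$ by \eqref{farsize}. The fine steps contribute at most $CT\e a^2$, and the bad steps at most $C|\mathcal B|$. Thus, apart from $\int e\,dt$, the total error is at most
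\[
C\e a+C\e\int|v^*|^2dt .
\]

Put $I=\int p^2d\tau$ along the arc. We first apply this estimate to $E$. By \eqref{rel3}, \eqref{basic2} and \eqref{oscE}, for small $\e$ we obtain the trace bound
\[
\int|v^*|^2dt\le Ca(1+I).
\]
By \eqref{rel1}, removing the tildes in the increments of $G$ and $Z$ costs $C\e\int|v^*|^2dt$. By \eqref{exp}, at $u^*$ we have
\[
\dot x\,g-\psi=a^2\kappa\big(Vp-\tfrac12p^2\big)+O\big(\e a^2(p^2+V^2)\big),\qquad
\dot x\,\Theta-\Xi=a\kappa V(1+O(\e))+O(a^2p^2).
\]
With $\hat G=G/a$, we conclude that
\begin{equation}\label{incG}
\Big|\Delta\hat G-\int\big(Vp-\tfrac12p^2\big)d\tau\Big|\le C\e(1+I).
\end{equation}
For either choice of $V$ this gives $I\le C(1+|\Delta\hat G|)$, so $aI\le Ca^{1/3}$ by \eqref{crude}. The estimate for $Z$, together with \eqref{crude}, then yields
\begin{equation}\label{incX}
\Big|\Delta X-\int V\,d\t\,\Big|\le C\e^{1/3}+C\e\int|V|\,d\tau ,
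\end{equation}
where $d\t\,$ stands for $d\tau$. For constant $V$, the constants here depend also on the bound for $V$.

\medskip
\noindent$\bullet$ \textbf{Regularity of the limit potential.}
From now on we label points by $(\tau,X)$. Let $z,z'\in\frac12\mathcal R$, with $\tau'-\tau$ bounded below by a fixed positive number, and let $V_0=(X'-X)/(\tau'-\tau)$. Fix a small $\nu>0$. Steer forward from $z$ with $V=V_0+\nu$, and backward from $z'$ with $V=V_0-\nu$. By \eqref{incX}, the two curves stay in $\mathcal R$ and cross. We apply \eqref{incG} on the two arcs ending at the crossing point, maximize the integrand in $p$, and let $\nu\to0$. This gives, uniformly in $z,z'$,
\begin{equation}\label{jensen}
\hat G(z')-\hat G(z)\le\frac{(X'-X)^2}{2(\tau'-\tau)}+o(1).
\end{equation}
Each of the ranges $\frac25\sigma\le\pm\tau\le\frac12\sigma$ contains a time at which $\vv\le Ca$ and the omitted terms are negligible. At such a time $|\hat G|\le C$, by \eqref{means}. Hence \eqref{jensen} gives $|\hat G|\le C$ on $\frac13\mathcal R$.

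Now steer from $z\in\frac16\mathcal R$ with $V=p$, in both directions of time. As long as the curve stays in $\frac13\mathcal R$, we have $I\le C$ and $|\Delta X|\le C|\Delta\tau|^{1/2}+o(1)$. So it reaches points $z^\pm\in\frac13\mathcal R$ with $\tau^\pm=\tau\pm\sigma_1$, for a fixed $\sigma_1>0$. By \eqref{incG}, \eqref{incX} and the Cauchy--Schwarz inequality,
\[
\pm\big(\hat G(z^\pm)-\hat G(z)\big)\ge\frac{(X^\pm-X)^2}{2\sigma_1}-o(1).
\]
Let $H^\pm(z')=(X'-X^\pm)^2/(2(\tau'-\tau^\pm))$. Applying \eqref{jensen} to $z'$ and $z^\pm$, we find for $z'\in\frac13\mathcal R$ with $|\tau'-\tau|\le\sigma_1/2$ that
\[
H^+(z')-H^+(z)-o(1)\le\hat G(z')-\hat G(z)\le H^-(z')-H^-(z)+o(1).
\]
On that range the functions $H^\pm$ are bounded in $C^2$ and solve $\pa_\tau H+\frac12(\pa_XH)^2=0$. Therefore a subsequence of $\hat G$ converges uniformly on $\frac16\mathcal R$. At every point, the limit $G_\infty$ is touched from above and from below by such solutions. Hence
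\begin{equation}\label{HJ}
\|G_\infty\|_{C^{1,1}(\frac17\mathcal R)}\le C,\qquad\pa_\tau G_\infty+\tfrac12(\pa_XG_\infty)^2=0 .
\end{equation}

\medskip
\noindent$\bullet$ \textbf{Conclusion.}
Let $\hat p=(w_1(u)-\xi)/a$. Since $d\tau\,dX=a\kappa\Theta(\ub)\,dt\,dx$, \eqref{basic2} shows that $\hat p$ is bounded in $L^2(\mathcal R)$. Also, $\pa_X\hat G=\hat p+O(a+|v|^2/a)$, and the error tends to zero in $L^1(\mathcal R)$. So $\hat p\rightharpoonup\pa_XG_\infty$.

For $\chi\in C_c^\infty(\frac17\mathcal R)$, Stokes' theorem for the form $\chi(\tau,Z)\,G\,dZ$ gives
\[
\iint\chi(\tau,Z)\,(\pa_tG\,\pa_xZ-\pa_xG\,\pa_tZ)\,dx\,dt=-\iint a\kappa\,\pa_\tau\chi(\tau,Z)\,G\,\pa_xZ\,dx\,dt .
\]
By \eqref{defect}, \eqref{rel1} and \eqref{exp}, the Jacobian on the left is
\[
\tilde g\,\tilde\Xi-\tilde\psi\,\tilde\Theta+O(e)=-\tfrac12\kappa\,\Theta(\ub)\,a^2\hat p^2+O(|v|^3+a^3+e).
\]
On the right, $\pa_xZ=\Theta(\ub)+O(|v|)$. Dividing by $a$ and using \eqref{cubic}, \eqref{crude} and \eqref{HJ}, we get
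\[
\frac12\iint\chi\,\hat p^2\,d\tau\,dX\longrightarrow\iint\pa_\tau\chi\,G_\infty=\frac12\iint\chi\,(\pa_XG_\infty)^2 .
\]
Thus $\hat p\to\pa_XG_\infty$ strongly in $L^2(\frac18\mathcal R)$.

By \eqref{means}, we can fix $c_1$ so that $\frac18\mathcal R$ contains $\{|t|\le2c_1T,\ |y|\le3c_1\}$. On this set,
\[
\iint\big|w_1(u)-\xi-a\,\pa_XG_\infty(\tau,X)\big|^2dx\,dt=o(a).
\]
By \eqref{HJ}, the function $a\,\pa_XG_\infty(\tau,X)$ oscillates by at most $Ca/M$ on each square $Q_{1/M}$ of the $(t,x)$-plane contained in this set. Hence $\int_{|t|\le c_1T}\Omega\,dt\le(CM^{-2}+o(1))a$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{prop:osc}}
We fix $M$ below, take $\e$ from Lemma \ref{lem:tube} for both families, and set $\e_*=\e^6$. The proof of the lemma shows that any sufficiently small $\e$ will do. Given $z_0$ and $r\le1$, let
\[
\varpi(z)=e^{-|z-z_0|/r},\qquad S(\ell)=\limsup_{n\to\infty}\int\varpi\,(b^n_\ell)^2,\qquad\mathcal A=\limsup_{n\to\infty}\M\n^n(z_0,r).
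\]

\noindent$\bullet$ \textbf{Summation over characteristics.}
Take $\ell\le r/10$, and dilate so that $\ell=1$. The characteristics $\Gamma(t;x_0)$, with $\Gamma(0;x_0)=x_0$, foliate the plane. Along each of them we apply Lemma \ref{lem:1d} with
\[
F=b_{10}^2+\beta/\e+r^{-2},\qquad W=\varpi\,\pa_{x_0}\Gamma .
\]
This is legitimate because $|\pa_x\lambda_1([u]_1)|\le Cb_{10}$. Note that $T(t)\le r$.

If $T(t)\ge2/\e$, Lemma \ref{lem:tube} applies with $T(t)/2$ in place of $T$. It gives
\[
\frac1{T(t)}\int_{|s-t|\le c_1T(t)/2}\Omega\,ds\le\frac{C}{M^2T(t)^2}.
\]
We multiply by $W(t)$ and integrate in $t$. Since $T$ and $W$ are comparable on each of these intervals, Fubini's theorem yields
\[
\int_{\{T\ge4/\e\}}W\Omega\,dt\le CM^{-2}\int WT^{-2}dt .
\]
Where $T<4/\e$, we simply have $\Omega\le Cb_{10}^2\le C(\e_*^2+\beta)\le C\e(T^{-2}+F)$. By Lemma \ref{lem:1d}, therefore, $\int W\Omega\le CM^{-2}\int WF$. Integrating in $x_0$, we obtain
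\[
\limsup_{n\to\infty}\int\varpi\,\omega_{1/M}^2\le CM^{-2}\limsup_{n\to\infty}\int\varpi F .
\]
To be precise, we run this argument with $\Omega$ set to zero outside a large square, so that all arcs lie in a bounded region. The part left out is uniformly small because $\varpi$ is integrable.

By the definition of $\M$, we have $\n(Q_R(z_0))\le R^2\M\n(z_0,r)/r$ for $R\ge r$. Together with the Hardy--Littlewood inequality, this gives $\int_{Q_R(z_0)}\beta\le CR^2\M\n(z_0,r)/r$. Hence $\int\varpi\beta\le Cr\M\n(z_0,r)$.

\medskip
\noindent$\bullet$ \textbf{Iteration.}
We add the estimate for the second family, use \eqref{cons}, and undo the dilation:
\[
S(\ell/M)\le CM^{-2}S(10\ell)+C_M(\ell r\mathcal A+\ell^2),\qquad\ell\le r/10 .
\]
Now fix $M$ so that $CM^{-2}\le(10M)^{-3/2}$. Since $S\le Cr^2$, iteration gives
\[
S(\ell)\le C\ell r\big((\ell/r)^{1/2}+\mathcal A\big),\qquad0<\ell\le r .
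\]
In particular $P^n$ is precompact in $L^2_{loc}$. Any limit has the form $\Phi(u)$, with $\dv\Phi(u)=0$.

Pass to a subsequence along which $\n^n$ also converges weakly, and let $\n$ be the sum of its limit and Lebesgue measure. Since $\n^n(Q_R(z_0))\le8R^2$ for $R\ge|z_0|+1$, we have $\mathcal A\le C\M\n(z_0,r)$ along this subsequence. Thus \eqref{tame} holds. \qed

\section{Liouville theorem}

\begin{proposition}\label{prop:liou}
Every tame function is constant.
\end{proposition}

For an entropy pair $(g,\psi)$ we write $\mu_g=\pa_tg(u)+\pa_x\psi(u)$. Following \cite{DOW}, we call $u:\R^2\to K$ \emph{split} if there is a measure $\mu\ge0$, with $\mu(Q_R(0))\le C_0R$ for all $R$, such that
\[
\mu_g=\gamma(g)\,\mu,\qquad\gamma(g)\in\R,
\]
for every smooth entropy pair. The multiples of $\mu$ form a closed space of distributions, so the same then holds for the pairs of Lemma \ref{lem:ent}(2). The reflection $z\mapsto-z$ preserves the class of split functions and reverses the sign of $\gamma$.

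\subsection{Separation of level sets}

\begin{lemma}\label{lem:sep}
Let $u$ be split and $\xi_0<\xi_3$. There is a set $\mathcal S$ of locally finite perimeter such that, up to null sets,
\[
\{w_1(u)>\xi_3\}\subset\mathcal S\subset\{w_1(u)>\xi_0\}.
\]
The same holds for $w_2$. If all $\mu_g$ vanish, then $u$ is constant.
\end{lemma}

\begin{proof}
We may assume $\xi_0,\xi_3\in w_1(K)$. Insert levels $\xi_0<\xi_1<\xi_2<\xi_3$ and fix a large $k$. We consider the entropies $g^\pm$ at these four levels, with exponents $k$ and $4k$. All their velocities are less than $1$ in absolute value.

\medskip
\noindent$\bullet$ \textbf{Case 1: $\gamma(g^+)\gamma(g^-)\ge0$ for some $g^+$ at a level $\xi'$ and some $g^-$ at a level $\xi<\xi'$.}
By reflection, we may assume that both numbers are nonnegative. Let $g$ be either of the two entropies, with velocity $V$. For a.e.\ $t_0$ there is a measure on solutions $Y:[t_0,\infty)\to\R$ of $\dot Y=V(u(t,Y))$, with initial marginal $g(u(t_0,x))\,dx$ and space-time marginal at most $g(u)\,dx\,dt$. This is the superposition principle, and its usual proof \cite[Theorem 8.2.1]{AGS} applies. Indeed, mollify $g$ and $Vg$ with a positive kernel. Since the source is nonnegative, the flow of the quotient carries the mollified density at time $t_0$ to a density below the mollified one, and one passes to the limit.

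We call these curves \emph{upper} for $g^+$ and \emph{lower} for $g^-$. Along almost every such curve, almost every point is a Lebesgue point of all the cut entropies and fluxes that we use, and $g(u)>0$ there.

Fix such an upper curve $Y$. On bounded time intervals, $\rho^{-1}\iint_{|x-Y(t)|<\rho}g^-(u)\to0$ as $\rho\to0$. A lower curve that crosses this strip spends a time at least $\rho$ in it. Hence almost no lower curve crosses $Y$.

Write $z\prec z'$ if $x'-x>|t'-t|$. An \emph{alternating chain} is a sequence $z_1\prec z_2\prec\cdots$ in which $z_j$ is a density point of $\{w_1(u)>\xi'\}$ for odd $j$, and of $\{w_1(u)\le\xi\}$ for even $j$. Given a chain of length $2N$, Fubini's theorem provides alternately upper and lower curves $Y_j$, starting near $z_j$, with $Y_1\le\dots\le Y_{2N}$ for all $t$ beyond some $t_0$.

Let $g^\circ=g^+_{\xi,k/4}$, with velocity $V^\circ$. By \eqref{vel}, $(V^\circ-\dot Y_j)g^\circ\le-c<0$ a.e.\ along the upper curves, while $g^\circ=0$ a.e.\ along the lower ones. For odd $j$, integrate the equation for $g^\circ$ over the open region $\mathcal D_j$ between $Y_j$ and $Y_{j+1}$. By the Lebesgue point property, the boundary fluxes take their pointwise values. For a.e.\ $t_1>t_0$ this gives
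\[
0\le\int_{Y_j(t_1)}^{Y_{j+1}(t_1)}g^\circ(u)\,dx\le C_j-c\,(t_1-t_0)+|\gamma(g^\circ)|\,\mu(\mathcal D_j\cap\{t_0<t<t_1\}).
\]
The regions are disjoint. Summing over $j$ and letting $t_1\to\infty$, we obtain
\begin{equation}\label{chains}
cN\le C_0|\gamma(g^\circ)| .
\end{equation}

Let $N(z)$ be the maximal length of an alternating chain whose points all precede $z$, with $N(z)=0$ if there is none. By \eqref{chains} this function is bounded. It is monotone for $\prec$, so its superlevel sets are trivial or bounded by Lipschitz graphs. At a density point of $\{w_1(u)>\xi'\}$ it is odd, since a chain of even length could be extended by a nearby density point. For the same reason it is even at a density point of $\{w_1(u)\le\xi\}$. So $\mathcal S=\{N(z)\text{ is odd}\}$ has the required properties.

If all $\mu_g$ vanish, we take $\gamma=0$, $\xi=\xi_0$ and $\xi'=\xi_3$. By \eqref{chains} and its reflection, no density point of one of the two sets is comparable with a density point of the other. If both sets had positive measure, an upper and a lower curve would provide such points at the same time. Hence one of the sets is null. Since $\xi_0<\xi_3$ are arbitrary, $w_1(u)$ is constant, and so is $w_2(u)$.

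\medskip
\noindent$\bullet$ \textbf{Case 2: there is no such pair.}
Compare the entropies at the levels $\xi_1,\xi_2$ with $g^-_{\xi_0,k}$ and $g^+_{\xi_3,k}$. After a reflection, at these two levels all $\gamma(g^+)$ are positive and all $\gamma(g^-)$ are negative. We normalize the entropies so that $\gamma=\pm1$, and set
\[
\varrho_1=g^+_{\xi_1,k}+g^-_{\xi_1,4k},\qquad\varrho_2=g^+_{\xi_2,4k}+g^-_{\xi_2,k}.
\]
The densities $\varrho_i(u)$ are conserved and lie between positive constants. Their velocities satisfy $V_2-V_1\ge c>0$, as one checks from \eqref{vel} in each of the three ranges of $w_1$.

Define $Z_i$ by $\pa_xZ_i=\varrho_i$ and $\pa_tZ_i=-V_i\varrho_i$. Each $(t,Z_i)$ is a bi-Lipschitz coordinate system on $\R^2$. At fixed $Z_1$ we have $\pa_tZ_2=-(V_2-V_1)\varrho_2\le-c$, so $(Z_1,Z_2)$ is one too. In the coordinates $(t,Z_i)$, the inequality $\mu_{g^+}\ge0$ at the level $\xi_i$ reads $\pa_t\mathbf 1_{\{w_1(u)>\xi_i\}}\ge0$. Thus $\mathbf 1_{\{w_1(u)>\xi_1\}}$ is nonincreasing in $Z_2$, and $\mathbf 1_{\{w_1(u)>\xi_2\}}$ is nondecreasing in $Z_1$.

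Let $\mathcal S$ be the union of the quadrants $\{Z_1>Z_1(z),\ Z_2<Z_2(z)\}$ over all density points $z$ of $\{w_1(u)>\xi_2\}$. Up to null sets, it contains $\{w_1(u)>\xi_2\}$ and is contained in $\{w_1(u)>\xi_1\}$. Its boundary is a monotone curve in the coordinates $(Z_1,Z_2)$, so it has locally finite length.
\end{proof}

\subsection{Concentration of the entropy production}

\begin{lemma}\label{lem:conc}
Let $u$ be tame. There is a Radon measure $\nu$, concentrated on a set $\Sigma$ of $\sigma$-finite $\mathcal H^1$ measure, such that $|\mu_g|\le C\|g\|_{C^2}\,\nu$ for every smooth entropy pair. In particular $\mu_g\ll\mathcal H^1|_\Sigma$.
\end{lemma}

\begin{proof}
With $R_\ell=f([u]_\ell)-[f(u)]_\ell$, we have
\[
\pa_tg([u]_\ell)+\pa_x\psi([u]_\ell)=\pa_x\big(g'([u]_\ell)R_\ell\big)-\pa_x\big(g'([u]_\ell)\big)R_\ell .
\]
The last term is bounded by $C\|g\|_{C^2}b_\ell^3/\ell$. By \eqref{tame}, $b_\ell^2/\ell$ is locally bounded in $L^1$. So we may take for $\nu$ a weak limit of $b_\ell^3/\ell$ as $\ell\to0$.

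We claim that for each $\alpha>0$ there is $c_\alpha>0$ such that
\begin{equation}\label{epsreg}
\ell\le c_\alpha,\quad\M\n(z,\ell)\le c_\alpha\quad\Longrightarrow\quad b_\ell(z)\le\alpha .
\end{equation}
Otherwise, rescale a sequence of counterexamples $Q_\ell(z)$ to $Q_1(0)$. By \eqref{tame}, a subsequence converges strongly to a nonconstant weak solution satisfying $\int b_\ell^2\le C\ell^{3/2}$ locally. By the first paragraph, this solution conserves all entropies. That contradicts Lemma \ref{lem:sep}.

Let $\Sigma$ be the set where $\n(Q_r(z))\ne o(r)$, which is $\sigma$-finite for $\mathcal H^1$. By Egorov's theorem, it suffices to show that $\nu(\mathcal K)=0$ for every compact $\mathcal K$ on which $\n(Q_r(z))/r\to0$ uniformly. Take bounded open sets $\mathcal K\subset O\Subset O'$. The restrictions of $\n$ to $\mathcal K$ and to $\R^2\setminus O'$ contribute $o(1)$ to $\M\n(\cdot,\ell)$, uniformly on $O$, as $\ell\to0$. So \eqref{epsreg} and the Hardy--Littlewood inequality give, for small $\ell$,
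\[
|O\cap\{b_\ell>\alpha\}|\le C_\alpha\,\ell\,\n(O'\setminus\mathcal K).
\]
Hence $\nu(\mathcal K)\le C\alpha+C_\alpha\n(O'\setminus\mathcal K)$. We let $O'$ shrink to $\mathcal K$, and then $\alpha\to0$.

Finally, a measure that is the divergence of a bounded field in the plane vanishes on $\mathcal H^1$-null sets \cite{ChF}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:liou}}
Choose smooth entropy pairs $(g_i,\psi_i)$ that are dense, in the uniform norm on $K$, among all such pairs. Choose $c_i>0$ with $\sum c_i\|g_i\|_{C^2}<\infty$, and let $\mu^0=\sum c_i|\mu_{g_i}|$. If $\mu^0=0$, then $u$ is constant by Lemma \ref{lem:sep}. Suppose that $\mu^0\ne0$.

By Lemma \ref{lem:conc} and the density theorems for $\mathcal H^1$ \cite[Section 2.9]{AFP}, $\mu^0$-a.e.\ point $z_0$ satisfies
\[
0<\limsup_{r\to0}\frac{\mu^0(Q_r(z_0))}r<\infty,\qquad\limsup_{r\to0}\frac{\n(Q_r(z_0))}r<\infty ,
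\]
and is a Lebesgue point of every $d\mu_{g_i}/d\mu^0$. Blow up at such a point, along radii $r_j\to0$ that realize the first limit superior. The rescaled measures $\n_j$ satisfy $\n_j(Q_R(0))\le C(R+r_jR^2)$. By \eqref{tame}, a subsequence of $u(z_0+r_j\,\cdot)$ therefore converges strongly to a tame function $u_\infty$. This function is split, with a measure $\mu\ne0$ and with $\gamma(g_i)=(d\mu_{g_i}/d\mu^0)(z_0)$. In particular $\sum c_i|\gamma(g_i)|=1$.

Apply Lemma \ref{lem:sep} to $u_\infty$, for both families and all rational levels. This gives countably many sets of locally finite perimeter. By the theorems of De Giorgi and Federer \cite[Theorems 3.59 and 3.61]{AFP}, at $\mathcal H^1$-a.e.\ point each of them blows up to the empty set, the plane, or a half-plane. The half-planes have a common boundary line, because the tangents of two rectifiable sets agree a.e.\ on their intersection. Hence $u_\infty$ blows up at such a point to a constant state on each side of a line.

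Since $\dv\Phi(u_\infty)=0$, the two states are equal. This follows from (H3), or from conservation of $u$ if the line is $\{t=0\}$. Thus $\mathcal H^1$-a.e.\ point is a Lebesgue point of $u_\infty$.

Take $i$ with $\gamma(g_i)\ne0$. At a Lebesgue point $z$, testing $\mu_{g_i}=\gamma(g_i)\mu$ with a cutoff function gives $\mu(Q_r(z))=o(r)$. But by Lemma \ref{lem:conc}, the nonzero measure $\mu$ is absolutely continuous with respect to $\mathcal H^1$ on a $\sigma$-finite set. It therefore has positive upper density on a set of positive $\mathcal H^1$ measure. This is a contradiction. \qed

\section{Proof of Proposition \ref{prop:main}}

We may assume $\e_0\le\e_*$. For $N\ge1$ let
\[
\delta_N=\inf\big\{\M\m(z,r):\ (P,\m,h)\in\mathcal F,\ z\in\R^2,\ h\le r\le Nh,\ b_r(z)\ge\e_0\big\}.
\]
Each $\delta_N$ is positive. Indeed, given $\theta>0$, if $\M\m(z,r)$ is small enough in terms of $\theta$ and $N$, then (A3) gives $b_h\le\theta$ on $Q_r(z)$. Comparing overlapping squares, we get $b_r(z)\le C_N\theta$. The sequence $\delta_N$ is nonincreasing, and we must show that it does not tend to zero.

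Suppose that it does. For each large $N$ choose a competitor with $\M\m(z,r)\le2\delta_N$, and rescale it so that $z=0$ and $r=1$. We obtain $(P^N,\m^N,h_N)\in\mathcal F$ with
\[
b_1^N(0)\ge\e_0,\qquad\M\m^N(0,1)\le2\delta_N,\qquad Nh_N\ge1 .
\]
Then $\m^N\to0$ locally. Also $h_N\to0$, because $\delta_{N'}>0$ for every fixed $N'$.

Put $\n^N=\m^N/\delta_N$. Then $\M\n^N(0,1)\le2$, and \eqref{pack} holds by the definition of $\delta_N$. By Propositions \ref{prop:osc} and \ref{prop:liou}, a subsequence of $P^N$ converges in $L^2_{loc}$ to a constant $\Phi(c)$. This contradicts $b_1^N(0)\ge\e_0$ and completes the proof. \qed

\end{document}
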